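# Stability in the genus and the degree for the Kontsevich space of stable maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the homology of the Kontsevich space $\overline{\mathcal M}_{g,n}(X,\alpha)$ in a fixed homological degree, using operators that increase $g$ and $\alpha$ and are modelled on the Witt algebra. We prove that this homology is a noetherian module with rational Hilbert series in two situations: as $(g,n)$ varies, for any projective $X$ and fixed $\alpha$; and as $(\alpha,n)$ varies, for any flag variety $X$ and fixed $g$.

## 1. Introduction

Fix a complex projective variety $X$ and a curve class $\alpha$. A point of $\overline{\mathcal M}_{g,n}(X,\alpha)$ is a map of class $\alpha$, with finitely many automorphisms, from a connected $n$-pointed nodal curve of genus $g$ to $X$. Tosteson [T2] showed that for fixed $X,\alpha,g,i$ the groups $H_i(\overline{\mathcal M}_{g,n}(X,\alpha))$ form a finitely generated module over $\mathbf{FS}^{\rm op}$, the opposite of the category of finite sets and surjections. This controls the limit $n\to\infty$.

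For smooth curves, the other two parameters are the subject of classical stability theorems: Harer's for the genus [Ha] and Segal's for the degree [Se]. We prove stability in each of these parameters for Kontsevich spaces, uniformly in $n$. We begin with the numerical consequences.

**Theorem 1.1.** *Fix $i\in\mathbb N$.*

1. *Let $X$ be any projective variety, and fix $\alpha$. Then*
$$\sum_{g,n}\dim H_i(\overline{\mathcal M}_{g,n}(X,\alpha),\mathbb Q)\,q^gt^n$$
*is rational. Its denominator is a power of $\prod_{j=1}^h(1-jt)(1-q^j)$ for some $h$.*

2. *Let $X=G/P$ be a flag variety of Picard rank $\rho$, and fix $g$. Identify effective classes with $\mathbb N^\rho$. Then*
$$\sum_{\alpha,n}\dim H_i(\overline{\mathcal M}_{g,n}(X,\alpha),\mathbb Q)\,q_1^{\alpha_1}\cdots q_\rho^{\alpha_\rho}t^n$$
*is rational. Its denominator is a power of $\prod_{j=1}^h(1-jt)(1-q_1^j)\cdots(1-q_\rho^j)$ for some $h$.*

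3. *Both series remain rational when $H_i$ is replaced by its $S_n$-invariants.*

4. *In either situation, only finitely many simple Hodge structures occur as subquotients of the groups $H_i$.*

For example, $b_i(\overline{\mathcal M}_{g,n}(\mathbb P^r,d))$ is eventually a quasi-polynomial in $d$ for every fixed $g,n$, and in $g$ for every fixed $d,n$. Quasi-polynomials are unavoidable, since $b_2(\overline{\mathcal M}_{0,0}(\mathbb P^2,d))=\lfloor d/2\rfloor+1$.

Behind Theorem 1.1 is a module structure. Let $\epsilon_1,\dots,\epsilon_\rho$ be the basis of $\mathbb N^\rho$.

**Definition 1.2.** A *module* consists of finite-dimensional complex vector spaces $M_{w,I}$, indexed by a weight $w\in\mathbb N^\rho$ and a finite set $I$. They are functorial for bijections of $I$ and carry natural maps
$$\delta_j:M_{w,I}\to M_{w,I\sqcup *}\quad(j\in I),\qquad e_{a,k}:M_{w,I}\to M_{w+k\epsilon_a,I}\quad(1\le a\le\rho,\ k\ge1).$$
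No relations are imposed.

A *standard* module has the form $\mathbb C[x_v:v\in V]\otimes W\otimes\mathsf P_I$. Here $V=V_1\sqcup\dots\sqcup V_\rho$ is a finite set partitioned into *colors*, $W$ is a finite-dimensional vector space, and $\mathsf P$ is a finitely generated $\mathbf{FS}^{\rm op}$ module. The variable $x_v$ has weight $\epsilon_a$ for $v\in V_a$, and an overall shift of weights is allowed. The map $\delta_j$ acts on $\mathsf P$ through the surjection sending $*$ to $j$, and
$$e_{a,k}=\sum_{v\in V_a}x_v^k\,(x_v\partial_v+\lambda_v+k\mathsf B_v)$$
for some $\lambda_v\in\mathbb C$ and $\mathsf B_v\in\operatorname{End}W$.

A module is *tame* if it has a finite filtration whose graded pieces are subquotients of standard modules.

**Theorem 1.3.** *For every $i$, the following groups form a tame module, in which the $\delta_j$ give the $\mathbf{FS}^{\rm op}$ action of* [T2]:

- **(Gen)** *$H_i(\overline{\mathcal M}_{w,I}(X,\alpha),\mathbb C)$, for $X$ projective, $\alpha$ fixed and $\rho=1$;*
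- **(Deg)** *$H_i(\overline{\mathcal M}_{g,I}(X,w),\mathbb C)$, for $X=G/P$ and $g$ fixed.*

*In particular these modules are finitely generated.*

The operator $e_{a,k}$ attaches a tail at each point of a divisor on the curve. This divisor is canonical in (Gen), and is the preimage of a Schubert divisor in (Deg). Its degree is linear in $w$, which is the source of the vector fields in Definition 1.2.

The proof divides a stable map into a *core*, which the operators leave unchanged, and *bubbles*. Bubbles move in smooth proper spaces, where the operators can be computed (§5). The Kontsevich space itself is singular, and its strata contribute with cancellation. We handle this by a noetherianity theorem (§2) and a stratification preserved by the operators (§3). Finally, large cores do not contribute to $H_i$ (§4).

In genus zero, the Betti numbers were computed by Getzler–Pandharipande for $\mathbb P^r$ [GeP] and by Bagnarol for Grassmannians [Ba]. Oprea proved that the cohomology is tautological for flag varieties of type A [Op]. In positive genus, Kannan–Song computed Euler characteristics [KS1] and proved a stability theorem for the virtual Hodge numbers of the open locus [KS2]. These invariants do not determine Betti numbers of a singular space. When $X$ is a point, Theorem 1.1(4) follows from work of Canning–Larson–Payne [CLP]. Our Lemma 5.2 adapts the arguments of [Op] and [CLP].

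Noetherianity for tensor modules over Witt algebras is due to Sam–Snowden–Tosteson [SST] and Feigin–Kanel-Belov–Khoroshkin [FKK]. Our proof of Theorem 2.1 follows the strategy of [FKK]. What we add is the $\mathbf{FS}^{\rm op}$ variable and the noncommuting matrices $\mathsf B_v$, which arise when $\rho>1$.

We do not estimate $h$, and we make no claim when $g$ and $\alpha$ grow simultaneously.

### 1.1. Notation and conventions

From now on, (co)homology has complex coefficients. We use Deligne–Mumford stacks and their coarse spaces interchangeably. Seminormalization is a homeomorphism, and we suppress it from the notation.

In (Deg), $H_1,\dots,H_\rho$ are the Schubert divisor classes, $\epsilon_a$ is the class of the Schubert line dual to $H_a$, and $|w|=\sum_a w_a$.

By [SS], finitely generated $\mathbf{FS}^{\rm op}$ modules are noetherian. Their Hilbert series are rational, with denominator a product of factors $1-jt$. They are closed under convolution and shifts [T2, §2.1].

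## 2. Tame modules and definition of the action

### 2.1. Closure properties and noetherianity

The tensor product of two modules is the sum of the spaces $M_{w_1,I_1}\otimes M'_{w_2,I_2}$ over decompositions of $w$ and $I$. On it, $e_{a,k}$ acts by the Leibniz rule, and $\delta_j$ acts on the factor containing $j$.

Tame modules are closed under subquotients, extensions and tensor products. A module supported on finitely many pairs $(w,|I|)$ is tame.

**Theorem 2.1.** *A tame module $M$ is noetherian. If the $\delta_j$ make each $M_w$ an $\mathbf{FS}^{\rm op}$ module, then for some $h$,*
$$\prod_{a=1}^\rho\prod_{j=1}^h(1-q_a^j)\cdot\sum_w[M_w]\,q^w$$
*is a polynomial with coefficients in the Grothendieck group of finitely generated $\mathbf{FS}^{\rm op}$ modules.*

Fix a standard module. Let $\mathfrak S$ be the group of color-preserving permutations of $V$, and put $A=\mathbb C[x_v]^{\mathfrak S}$. Let $\Delta\in A$ be the product of all $x_v$ and of all $x_u-x_v$ over ordered pairs $u\ne v$ of the same color. Put
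$$\xi_v=x_v\partial_v+\lambda_v,\qquad V^0=\{v:\mathsf B_v=0\},\qquad V^1=V\setminus V^0,\qquad \Theta=\prod_{v\in V^0}\xi_v.$$
Let $\mathcal U$ be the algebra of operators generated by the $e_{a,k}$.

**Lemma 2.2.** *Suppose that $W$ is simple under the $\mathsf B_v$, and that no $\mathsf B_v$ is the identity. Then $\Delta^{n_0}A\,\Theta\subset\mathcal U$ for some $n_0$.*

*Proof.* **Step 1: universal identities.** Regard the $\mathsf B_v$ as free noncommuting symbols, and put $e_v(k)=x_v^k(\xi_v+k\mathsf B_v)$ for $k\in\mathbb Z$. For $J\subset V$, call a family indexed by $K\in\mathbb Z^J$ *elementary* if it has the form
$$Z_K=q(K)\,e_{v_1}(k_1)\cdots e_{v_p}(k_p),$$
where $q$ is a polynomial and $\{v_1,\dots,v_p\}=J$. We require, for each $v\in J$, that the $k_j$ with $v_j=v$ add up to $K_v$ and that all but one of them are constant.

Call a noncommutative polynomial $c$ in the $\mathsf B_v$ *$J$-realizable* if $q(K)x^Kc$ is a sum of elementary families for some polynomial $q\neq0$. Such $c$ form a vector space. They have the following properties.

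(a) The product of a $J$-realizable and a $J'$-realizable element is $(J\cup J')$-realizable. To see this, multiply the two identities, giving $K_v$ a generic constant value in the second one for $v\in J\cap J'$.

(b) $\mathsf B_v(1-\mathsf B_v)$ is $\{v\}$-realizable. Indeed, $x_v^K\mathsf B_v(1-\mathsf B_v)$ is the coefficient of $l^2$ in $e_v(K-l)e_v(l)$, and coefficients can be extracted by interpolation.

(c) For $u\ne v$, the commutator $[\mathsf B_u,\mathsf B_v]$ is $\{u,v\}$-realizable, since $[e_u(k),e_v(l)]=kl\,x_u^kx_v^l[\mathsf B_u,\mathsf B_v]$. If $c$ is $J$-realizable, then $[\mathsf B_v,c]$ is $(J\cup\{v\})$-realizable. This follows from
$$[e_v(k),x^Lc]=x_v^kx^L(L_vc+k[\mathsf B_v,c]),$$
with $k=K_v$ if $v\notin J$ and $k=1$ if $v\in J$.

(d) If $c$ is $J$-realizable, then $x^Kc^2$ is itself a sum of elementary families. Indeed, $q(K-L)q(L)x^Kc^2$ is such a sum for every constant $L$. Some coefficient of top degree in $L$ of $q(K-L)q(L)$ is a nonzero constant.

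**Step 2: choice of $c$.** Let $\mathcal G$ be the unital algebra generated by the elements $\mathsf B_v(1-\mathsf B_v)$ and the iterated commutators of length at least two, using only indices in $V^1$. Let $\mathcal I_v\subset\mathcal G$ be the ideal generated by $\mathsf B_v(1-\mathsf B_v)$ and the $[\mathsf B_u,\mathsf B_v]$. Every element of $\mathcal I=\prod_{v\in V^1}\mathcal I_v$ is $V^1$-realizable. It vanishes when any one $\mathsf B_v$, $v\in V^1$, is set to zero.

Let $\mathfrak S'\subset\mathfrak S$ be the stabilizer of $V^1$. For $\sigma\in\mathfrak S'$, let $W^\sigma$ denote $W$ with the symbol $\mathsf B_v$ acting as the matrix $\mathsf B_{\sigma v}$. An irreducible Lie algebra of matrices lies in the sum of its derived algebra and the scalars. So $W^\sigma$ is a simple $\mathcal G$-module.

Each $\mathcal I_v$ acts nontrivially on $W^\sigma$, because $\mathsf B_{\sigma v}$ is either noncentral or a scalar other than $0,1$. The image of $\mathcal G$ in $\operatorname{End}(\bigoplus_\sigma W^\sigma)$ is semisimple. Hence some $c\in\mathcal I$ acts as the identity on every $W^\sigma$.

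By (d), $Z_K=x^{K|_{V^1}}c^2\prod_{v\in V^0}e_v(K_v)$ is a sum of elementary families with $J=V$. Let $\sigma\in\mathfrak S$ act on such expressions by relabelling all indices. For $g=\sum g_Kx^K\in A$, substituting the actual matrices gives
$$\sum_{\sigma\in\mathfrak S}\sigma\Big(\sum_Kg_KZ_K\Big)=|\mathfrak S'|\,g\,\Theta,\tag{2.1}$$
since $c$ vanishes in the terms with $\sigma\notin\mathfrak S'$.

**Step 3: symmetrization.** It remains to show that the left side of (2.1) lies in $\mathcal U$ when $Z_K$ is a single elementary family and $g\in\Delta^{n_0}A$ with $n_0$ large. Let $\mathbf v=(v_1,\dots,v_p)$ be its word.

For a word $\mathbf u$ of length $p$ and a Laurent polynomial $F=\sum F_ky^k$ in $y_1,\dots,y_p$, put
$$E_{\mathbf u}(F)=\sum_k F_k\,e_{u_1}(k_1)\cdots e_{u_p}(k_p).$$
The product here is $\prod_j x_{u_j}^{k_j}$ times a polynomial of degree at most $p$ in $k$. So $E_{\mathbf u}(F)$ depends only on $F$ modulo $\mathfrak d_{\mathbf u}^{p+1}$, where $\mathfrak d_{\mathbf u}=(y_j-y_l:u_j=u_l)$.

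We have $\sum g_KZ_K=E_{\mathbf v}(F_0)$. Here $F_0$ is a fixed Laurent monomial times $q(x\partial)g$, with each $x_v$ renamed as one of the $y_j$ with $v_j=v$. Let $\Pi$ be the product of all $y_j$ and of all $y_j-y_l$ with $v_j\ne v_l$ of the same color. A power of the renamed $\Delta$ is divisible by $\Pi$ modulo $\mathfrak d_{\mathbf v}$. Hence a higher power is divisible by $\Pi$ modulo $\mathfrak d_{\mathbf v}^{p+1}$. So for large $n_0$ there is a polynomial $F\equiv F_0\pmod{\mathfrak d_{\mathbf v}^{p+1}}$ that is divisible by $\Pi^{p+1}$.

Let $a_j$ be the color of $v_j$. The element $\sum F_k\,e_{a_1,k_1}\cdots e_{a_p,k_p}$ of $\mathcal U$ equals $\sum_{\mathbf u}E_{\mathbf u}(F)$, summed over words with these colors. A term vanishes if $u_j=u_l$ for some pair with $v_j\ne v_l$. Since $\mathbf v$ uses every letter of $V$, the remaining words are the $\sigma\mathbf v$ with $\sigma\in\mathfrak S$. So this element is the left side of (2.1). ∎

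*Proof of Theorem 2.1.* It suffices to treat submodules of a standard module $M$. We induct on $|V|$. The case $V=\emptyset$ is [SS].

Let $\ell$ be a linear factor of $\Delta$. Then $[e_{a,k},\ell]\in\ell\,\mathbb C[x]$, so $DM$ is a submodule for any product $D$ of such factors. The quotient $\ell^jM/\ell^{j+1}M$ is standard with one variable fewer. For $\ell=x_v$, one deletes $v$. For $\ell=x_u-x_v$, one merges $u$ and $v$ into a variable with parameters $\lambda_u+\lambda_v+j$ and $\mathsf B_u+\mathsf B_v+j$. If $\ell^j$ exactly divides $D$, then $DM/\ell DM$ embeds in this quotient. So the theorem holds for every $M/DM$.

Filtering $W$, we may assume that it is simple. Replacing $M$ by $x_v^jM$ adds $j$ to $\lambda_v$, so we may assume that each $\xi_v$ is bijective. If $\mathsf B_v=1$, then $\xi_v$ is an isomorphism onto $M$ from the module with $\mathsf B_v$ replaced by $0$. Thus we may apply Lemma 2.2.

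For a submodule $N\subset M$, put
$$N'=\{z:Az\subset N\},\qquad N''=\{z:\Delta^jz\in N'\text{ for some }j\}.$$
These are $A$-stable submodules, because $[e_{a,k},A]\subset A$ and $[e_{a,k},\Delta]\in\Delta A$. The operator $\Delta^{n_0}\Theta\in\mathcal U$ preserves $N''$, so $\Theta$ does too. Since $\Theta$ is bijective on each finite-dimensional space $M_{w,I}$, we get $\Theta^{-1}N''=N''$. Lemma 2.2 gives $\Delta^{n_0}\Theta N\subset N'$. Hence $N\subset N''$.

By the Hilbert basis theorem and [SS], $M$ is noetherian for the commuting actions of $A$ and $\mathbf{FS}^{\rm op}$. So for some $j$,
$$\Delta^jN''\subset N\subset N'',\qquad N''/\Delta^jN''\hookrightarrow M/\Delta^jM.$$
The series of $\Delta^jN''$ has the required form by the Hilbert–Serre argument, since $A$ is a polynomial ring with generators of weights $l\epsilon_a$, $l\le|V_a|$. The series of $N/\Delta^jN''$ has it by induction.

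Finally, along an ascending chain of submodules $N$, the modules $N''$ stabilize. The chain then lies between some fixed $\Delta^jN''$ and $N''$, and it stabilizes by induction. ∎

### 2.2. Systems of spaces

A *correspondence* from $S$ to $S'$ consists of proper maps $p:T\to S$ and $T\to S'$, together with a *transfer* $Rp_*\mathbb C_T\to\mathbb C_S$. It gives maps $H_c^i(S')\to H^i_c(T)\to H^i_c(S)$, and dually a map $H^{BM}_i(S)\to H^{BM}_i(S')$.

A *system* is a collection of spaces $S_{w,I}$ with correspondences $\delta_j$ and $e_{a,k}$, indexed as in Definition 1.2. Its Borel–Moore homology in each degree is a module.

Maps $b:S_{w,I}\to B$ to a fixed space are *invariant* if the two composites $T\to B$ agree for every correspondence. Invariant stratifications are defined in the same way. For invariant $b$, the operators come from morphisms between the complexes $Rb_!\mathbb C$, compatibly with base change. So long exact sequences, transfers for finite coverings, and the Leray spectral sequence give the following.

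**Lemma 2.3.** *The module $H_i^{BM}(S)$ is tame in each of these cases:*

1. *$S$ has a finite invariant stratification whose strata have tame $H_i^{BM}$.*
2. *The base change of $S$ along a finite étale cover of the target of an invariant map has tame $H_i^{BM}$.*
3. *There is an invariant map $b$ to a connected variety such that all $R^qb_!\mathbb C$ are constant, and one fiber has tame Borel–Moore homology in every degree.*

### 2.3. The action

Let $Y_{w,I}$ be the Kontsevich space in Theorem 1.3. We also allow a fixed set $[m]$ of *auxiliary* markings in addition to $I$. Let $\pi:\mathcal C=Y_{w,I\sqcup*}\to Y_{w,I}$ be the universal curve, with sections $\sigma_l$. The correspondence $\delta_j$ is the map $\sigma_j$.

We choose a generically finite surjection $R_a\to X$ carrying one-pointed tails $\tau_{a,k}$, and a class $D_a\in H^2(\mathcal C)$.

- In (Gen), take $R_1=X$ and $D_1=\frac12c_1(\omega_\pi)$. The tail $\tau_{1,k}$ is a fixed smooth pointed curve of genus $k$, contracted to a point.
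- In (Deg), take $D_a=\mathrm{ev}_*^*H_a$. Pointed lines of class $\epsilon_a$ cover $X$. Choose a smooth projective family $R_a$ of them that is generically finite over $X$. The tail $\tau_{a,1}$ is the line. For $k\geq 2$, the tail $\tau_{a,k}$ consists of $k$ copies of the line, attached to a fixed contracted $(k+1)$-pointed $\mathbb P^1$.

Attaching $\tau_{a,k}$ at $*$ gives a map $\mathrm{gl}:\mathcal C\times_XR_a\to Y_{w+k\epsilon_a,I}$. Let $p_*$ be the base change of the trace of $R_a\to X$, normalized so that $p_*1=1$. Define the correspondence $e_{a,k}$ by
$$e_{a,k}^*(y)=\pi_*\big(D_a\cdot p_*\mathrm{gl}^*y\big).$$
Its transfer is the composite of $p_*$, multiplication by $D_a$, and the trace $R\pi_*\mathbb C[2]\to\mathbb C$.

The same construction applies to the *bubble systems* $\mathcal Y^m$. These are the spaces $\overline{\mathcal M}_{w,[m]\sqcup I}$ in (Gen), and the spaces $\overline{\mathcal M}_{0,[m]\sqcup I}(X,w)$ with $m\ge1$ in (Deg). On them we allow $D_a$ to be *twisted* to $D_a+\sum_{l\in[m]}\nu_{a,l}\sigma_l$, for any constants $\nu_{a,l}$.

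## 3. Stratification by cores

In §§3–4 we assume $\alpha\ne0$ and $m=0$ in (Gen), and $m=3$ in (Deg).

### 3.1. Cores

The *core* of a stable map $f:C\to X$ consists of a contraction $c:C\to\bar C$ and a map $\bar f$.

- In (Gen), $C\xrightarrow{c}\bar C\xrightarrow{\bar f}X$ is the Stein factorization. The curve $\bar C$ is seminormal. The *size* of the core is $p_a(\bar C)$.
- In (Deg), $\bar C$ is the stabilization of $C$ with its three auxiliary markings. The map $\bar f$ is the map to $X$ induced on the normalization of $\bar C$. The *size* is $|\deg\bar f|$.

Attaching tails and doubling markings do not change the core. Let $Y^{\le s}$ be the locus where the size is at most $s$.

**Lemma 3.1.** *Let $\mathcal D\to S$ be a smooth family of projective curves. Let $\varphi$ be a morphism from a fiberwise dense open subset of $\mathcal D$ to a polarized projective variety. The degree of the extended map $\varphi_s$ is constructible and lower semicontinuous on $S$. On each level set, $\varphi$ extends to a morphism after seminormalization.*

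*Proof.* The map $\varphi$ extends over a dense open subset of any reduced base, which gives constructibility. Over a curve in $S$, the limit of the graphs is the graph of $\varphi_s$ plus an effective vertical cycle. This gives semicontinuity, and shows that there is no vertical cycle if the degree is constant. On a level set, the closure of the graph therefore maps properly and bijectively to $\mathcal D$. ∎

**Proposition 3.2.** *The locus $Y^{\le s}$ is closed. It has a finite invariant stratification in which every stratum has a finite étale cover $S$, as in Lemma 2.3(2), with an invariant map to a variety $B$ carrying the following data.*

1. *A family of cores, such that $S$ parametrizes stable maps with an identification of their core with a member of the family. The contractions $c$ form a family over $S$.*
2. *A smooth family $\mathcal D\to B$ of normalizations of the cores.*
3. *A union $Z\subset\mathcal D$ of disjoint sections. It meets every component of every fiber, and contains the preimages of the singular points and auxiliary markings.*
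4. *On $\mathcal D^\circ=\mathcal D\setminus Z$, a trivialization of $\omega_{\mathcal D/B}$ in* (Gen)*, or of each $\bar f^*\mathcal O(H_a)$ in* (Deg)*.*

*Proof.* We first stratify so that each stratum maps to a Deligne–Mumford stack $\mathcal B$ of cores that is of finite type and independent of $w$ and $I$.

In (Gen), the length of $R^1f_*\mathcal O_C$ is $w-p_a(\bar C)$. It is upper semicontinuous, so $Y^{\le s}$ is closed. On a reduced base where this length is constant, the relative $R^1$ is flat. Then the relative $f_*\mathcal O$ is flat and commutes with base change. So each level set of the size maps to the stack of connected reduced curves with a finite map to $X$ and a fixed Hilbert polynomial. This is a proper Deligne–Mumford stack [AK].

In (Deg), curves contracted by $c$ specialize to curves contracted by $c$. So the size can only drop under specialization. Stratify by the size and by the dual graph of $\bar C$. By Lemma 3.1, applied étale locally, each stratum maps to the stack of stable curves with that graph and a map of that degree from the normalization to $X$.

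The data (2)–(4) exist at a geometric generic point of any closed substack of $\mathcal B$. They spread out to a variety $B$ that is finite étale over an open part of that substack. Noetherian induction gives a finite stratification of $\mathcal B$, and we pull it back. ∎

### 3.2. Localizing the operators

Fix $S\to B$ as in Proposition 3.2. Call $z\in\mathcal D^\circ_b$ *occupied* if $c^{-1}(z)$ is a curve or a marked point. Let $S^{(r)}$ be the locus with exactly $r$ occupied points.

Take a small disc in $\mathcal D_b^\circ$ with no occupied point on its boundary. The number of markings over the disc is locally constant on $S$, and so is the total weight of the curves contracted into it. In (Gen) this weight is the arithmetic genus of the preimage of the disc. In (Deg) it is the integral of $f^*H_a$ over the preimage minus the integral of $\bar f^*H_a$ over the disc, for a form representing $H_a$. By stability, each occupied point contributes positively. Hence $r$ is lower semicontinuous, and the occupied points vary continuously on $S^{(r)}$.

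The operators of §2.3 can create new occupied points, so we modify their correspondences. Let $T\subset\mathcal C$ be the closed set lying over $Z$ and over the occupied points. On its complement $c$ is an isomorphism, so Proposition 3.2(4) trivializes the line bundle defining $D_a$ there. This lifts $D_a$ to
$$H^2_T(\mathcal C)=\operatorname{Hom}(\mathbb C_T,\mathbb C_{\mathcal C}[2]).$$
The transfer of $e_{a,k}$ therefore factors through restriction to $T\times_XR_a$. We may replace $\mathcal C\times_XR_a$ by $T\times_XR_a$ without changing the module $H_*^{BM}(S)$. After this replacement, the strata $S^{(r)}$ and the positions of the occupied points are invariant.

Let $U_r$ parametrize a point $b\in B$ and $r$ distinct ordered points of $\mathcal D_b^\circ$. Ordering the occupied points gives a cover $\widetilde S^{(r)}$ of $S^{(r)}$, with an invariant map $\phi:\widetilde S^{(r)}\to U_r$.

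Given $u\in U_r$, a *site* is a point of $\bar C_b$ that is one of the $r$ chosen points or lies in the image of $Z$. The *bubble* at a site $z$ is $c^{-1}(z)$, with an additional auxiliary marking for each branch of $\bar C_b$ at $z$. It is *trivial* if it is a point. Otherwise it belongs to some $\mathcal Y^m$. In (Deg) we have $m\le2$, and the values of the map at the branch markings are prescribed by $\bar f$.

**Proposition 3.3.**

1. *The sheaves $R^q\phi_!\mathbb C$ are constant along the strata of a finite stratification of $U_r$ that is independent of $w$, $I$ and $q$. They are locally constant on the fibers of $U_r\to B$.*
2. *The homology of a fiber of $\phi$ is, up to a shift of weights, a tensor product of modules $M_z$ indexed by the sites. Each $M_z$ has a submodule whose quotient is supported on finitely many $(w,|I|)$. This submodule is the homology of a twisted system $\mathcal Y^m$ in* (Gen)*, and of a fiber of its evaluation map at one or two auxiliary markings in* (Deg)*.*

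*Proof.* Form the fiber product over $U_r$ of the spaces of possible bubbles at the sites, excluding the unmarked trivial bubble at the $r$ chosen points. Gluing bubbles to the core is a bijection from this space to $\widetilde S^{(r)}$. Its source is proper over $U_r$, so it is a homeomorphism.

In (Gen) the family is a product. In (Deg) each factor is pulled back from a $G$-equivariant family over $X$ or $X\times X$. The group $G$ has finitely many orbits there, with connected stabilizers, so the direct images are constant on orbits. This proves (1), since the factors that vary along a fiber of $U_r\to B$ are pulled back from $X$.

Over a fiber of $\phi$, the space $T$ is the disjoint union of the universal bubbles $T_z$. A neighborhood of $T_z$ consists of $T_z$ and a fixed disc for each branch. The line bundles and their trivializations near $T_z$ depend only on the bubble at $z$. Hence the $e_{a,k}$ act by the Leibniz rule.

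Suppose the bubble is nontrivial. The trace is the sum of the traces on $T_z$ and on the discs. On $T_z$, the class $D_a$ restricts to the corresponding class for the bubble system, plus $\frac12\sum_l\sigma_l$ in (Gen). The $l$-th disc contributes a constant multiple of $\sigma_l^*$. The constant is the order of the trivialization on that branch, which does not depend on $w$ or $I$. So the action on nontrivial bubbles is a twisted action. Trivial bubbles occur only for $w=0$ and $|I|\le1$. ∎

## 4. Bounds on cores

**Proposition 4.1.** *For each $i$ there is an $s$ such that $H_i(Y_{w,I}^{\le s})\to H_i(Y_{w,I})$ is surjective for all $w$ and $I$.*

We use the following form of Artin vanishing [BBD, §4.1].

(AV) *Let $Y$ be affine and locally cut out by $e$ equations in a smooth variety of dimension at least $d+e$. Then $H^j_c(Y,\mathcal V)=0$ for all $j<d$ and all local systems $\mathcal V$.*

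Vanishing of $H^j_c$ for $j<d$ passes from the strata of a finite stratification, and from the fibers of a map, to the total space.

**Lemma 4.2.** *Let $X=G/P$, and let $C$ be a smooth projective curve of genus $h$. Let $\mathrm{Mor}$ be the space of maps $C\to X$ of class $\beta$ with prescribed values at $m$ given points. For every local system $\mathcal V$,*
$$H^j_c(\mathrm{Mor},\mathcal V)=0\quad\text{for } j<|\beta|-(h+m)\dim X.$$

*Proof.* Stratify by the Schubert cell $\Omega$ that contains the image of the generic point of $C$. Let $\Sigma$ be a Bott–Samelson resolution of $\overline\Omega$, of dimension $l$. It is a tower of $\mathbb P^1$-bundles with sections. The preimages $\Sigma_1,\dots,\Sigma_l$ of these sections form the complement of $\Omega$. By [BK, Proposition 2.2.2],
$$-K_\Sigma=\Sigma_1+\dots+\Sigma_l+\Lambda,$$
where $\Lambda$ is pulled back from the sum of all fundamental weights on the full flag variety.

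Each map $f$ in the stratum has a unique lift $\tilde f$ to $\Sigma$, and $\deg\tilde f^*\Lambda\ge|\beta|$. By Lemma 3.1, after a further finite stratification we may identify the maps with their lifts. Consider a fiber $\Phi$ of the map sending $\tilde f$ to the tuple of divisors $E_j=\tilde f^*\Sigma_j$ on $C$.

We claim that $\Phi$ is affine. Write one stage of the tower as $\mathbb P(\mathcal E)$, with its section given by the kernel of a surjection $\mathcal E\to\mathcal O$. Suppose the map to the previous stage is given. A lift with divisor $E_j$ is a homomorphism from $\mathcal O(-E_j)$ to the pullback of $\mathcal E$ that lifts $\mathcal O(-E_j)\to\mathcal O$ and vanishes at no point of $E_j$. These homomorphisms form an affine scheme over the previous space of maps. Nonvanishing at a given point of $E_j$ removes the zero locus of a section of a line bundle. Prescribing values is a closed condition. This proves the claim.

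Near $\tilde f$, the scheme of maps $C\to\Sigma$ is cut out by $h^1(\tilde f^*T_\Sigma)$ equations in a smooth variety of dimension $h^0(\tilde f^*T_\Sigma)$ [Ko, §II.1]. Fixing the $E_j$ takes $\sum\deg E_j$ further equations. Fixing the values takes $m\dim X$ more. So (AV) applies to $\Phi$ with
$$d=\deg\tilde f^*\Lambda+l(1-h)-m\dim X\ \ge\ |\beta|-(h+m)\dim X.\qquad∎$$

*Proof of Proposition 4.1.* We show that the complement of $Y^{\le s}$ has $H^j_c=0$ for $j\le i$ when $s$ is large. This complement is a union of dual graph strata. Each is a finite quotient of the space $\mathcal M_\Gamma$ of stable maps whose dual graph is identified with $\Gamma$. So it suffices to treat $\mathcal M_\Gamma$.

**(Deg).** The curve $\bar C$ has at most $2g+1$ components. So one of them, $C_v$, has a class $\beta$ with $|\beta|>s/(2g+1)$. Let $h$ be its geometric genus, and let $p_1,\dots,p_m$ be its points over the nodes and markings of $\bar C$. Then $h+m\le2g+3$. The other special points of $C_v$ are ordinary markings or roots of rational tails.

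Consider the map on $\mathcal M_\Gamma$ that records the pointed curve $C_v$, the points $f(p_j)$, and the stable map away from $C_v$ and these tails. Up to a finite quotient, each fiber maps to a space $\mathrm{Mor}$ as in Lemma 4.2. The fibers of this second map parametrize the tails, and it is locally trivial because $X$ is homogeneous. Lemma 4.2 and the Leray spectral sequence give $H^j_c=0$ for
$$j<\frac{s}{2g+1}-(2g+3)\dim X.$$

**(Gen).** Fix a projective embedding of $X$, and put $d=\deg\alpha$. It suffices to treat one fiber of the map from $\mathcal M_\Gamma$ to the Chow variety. On this fiber, the image $E=f(C)$ is a fixed reduced curve of degree at most $d$. Let $E^\circ$ be its smooth locus with one point removed from each component. Then $b_1(E^\circ)\le b$ for a constant $b$ depending only on $d$ and the embedding.

Stratify the fiber by the number $r$ of points of $E^\circ$ over which $f$ is not étale or there is a marking. Away from these points, $\bar C$ is a covering of $E^\circ$ of degree at most $d$. So $\chi(\bar C)\ge-d(r+b)$. As $\bar C$ is connected and seminormal with at most $d$ components,
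$$s<p_a(\bar C)\le b_1(\bar C)\le1+d+d(r+b).$$
Thus $r>i$ if $s$ is large.

The stratum is a product of spaces $\mathcal M_{g_v,n_v}$, one for each contracted vertex, with a space parametrizing the pointed noncontracted components. By the Riemann existence theorem, the latter is a finite covering, in the orbifold sense, of the space of $r$ distinct unordered points of $E^\circ$. That space is smooth and affine of dimension $r$. So (AV) gives $H^j_c=0$ for $j<r$. ∎

## 5. Module structures on bubbles

**Proposition 5.1.** *For every $i$ and every twist, $H_i(\mathcal Y^m)$ is tame. In* (Deg)*, the same holds for each fiber of the evaluation map at one or two auxiliary markings.*

The spaces $\mathcal Y^m$ are smooth and proper, and we work dually with their cohomology. In (Gen), the target in this section is a point.

### 5.1. Decorated classes

Consider such a space with marking set $L$. Write $\gamma_l=\mathrm{ev}_l^*\gamma$ and $\kappa(b,\gamma)=\pi_*(\psi_*^b\gamma_*)$, where $\gamma$ runs through a homogeneous basis of $H^*(X)$. A *monomial* is a product of $\prod_{l\in L}\psi_l^{c_l}\gamma^{(l)}_l$ with $\kappa$ classes of positive degree. Its *$\psi$-weight* is the sum of the $c_l$ and of the indices $b$ of its $\kappa$ factors.

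A *decorated class* is the pushforward, along the gluing map of a stable graph, of a product of classes at the vertices. Each vertex carries a monomial, with one exception. In (Gen), vertices of genus at most $g_0$ may be declared *exceptional*, and these carry arbitrary classes.

**Lemma 5.2.** *Given $i$, there is a $g_0$ such that decorated classes span $H^i(\mathcal Y^m_{w,I})$ for all $w$ and $I$.*

*Proof.* The kernel of restriction to the locus of smooth curves is spanned by pushforwards from the normalized boundary divisors [De, 8.2.8]. The cohomology of such a divisor is spanned by products of classes from its vertices, or by invariant such products. In (Deg) this uses the Leray–Hirsch theorem for the evaluation map, which is a smooth proper fiber bundle over a simply connected base. By induction on the degree, it suffices to show that monomials span the lowest weight cohomology of the open locus, apart from the exceptional genera.

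In (Gen), $H^{\le i}(\mathcal M_{g,L})$ is generated by $\kappa$ and $\psi$ classes once $g$ exceeds a bound $g_0$ that is independent of $L$ [Ha, Lo, MW].

In (Deg), send the first marking to $\infty\in\mathbb P^1$ and allow the others to collide in $\mathbb A^1$. The resulting stack of curves is $[\mathbb A^{|L|-1}/\mathrm{Aff}]$, with cohomology $\mathbb C[\psi_1]$. Let $\mathfrak B$ be the smooth stack of principal $P$-bundles of degree $w$ on these curves. The stack of $P$-bundles on a fixed $\mathbb P^1$ has the same cohomology as the stack of bundles for the Levi factor. This is generated by the Künneth components of characteristic classes [AB]. By Leray–Hirsch, $H^*(\mathfrak B)$ is generated by $\psi_1$ and the classes $\gamma_1$ and $\kappa(0,\gamma)$, with $\gamma\in H^*(BP)$.

Now $[\mathcal M_{0,L}(X,w)/G]$ is the open substack of $\mathfrak B$ where the markings are distinct and the induced $G$-bundle is trivial. For smooth stacks, restriction to an open substack is surjective on lowest weight cohomology. So is pullback to a principal bundle under a connected linear group (compare [Op, §§1.2, 2.1]). The claim follows. ∎

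### 5.2. The action on monomials

The classes $\kappa(b,\gamma)$ are additive over the vertices of a graph. On the universal curve, the usual comparison formulas [AC] give
$$\kappa(b,\gamma)=\pi^*\kappa(b,\gamma)+\psi_*^{b-1}\gamma_*,\qquad \sigma_l^*\psi_l=\sigma_l^*\psi_*=0,\qquad c_1(\omega_\pi)=\psi_*-\sum_l\sigma_l,$$
where the term $\psi_*^{b-1}\gamma_*$ is absent for $b=0$. For $\psi^c=\prod_l\psi_l^{c_l}$, they also give
$$\pi_*(\psi_*^b\gamma_*\psi^c)=\kappa(b,\gamma)\psi^c\quad(b\geq1),\qquad \pi_*(\gamma_*\psi^c)=\kappa(0,\gamma)\psi^c+\sum_{c_l>0}\gamma_l\,\psi^c/\psi_l.$$
So $e_{a,k}^*$ and $\delta_j^*$ take monomials to linear combinations of monomials.

We compute them modulo *lower* monomials. These have fewer $\kappa$ factors, or equally many and smaller $\psi$-weight. Write $[\mu]_w$ for the monomial $\mu$ in weight $w$. We have
$$\mathrm{gl}^*\kappa(b,\gamma)=\pi^*\kappa(b,\gamma)+\psi_*^{b-1}\gamma_*+\kappa(b,\gamma)|_{\tau_{a,k}}.$$
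Expand $\mathrm{gl}^*\mu$ accordingly. Since $\pi_*$ creates at most one $\kappa$ factor, only terms that use the last two summands at most once can matter.

In (Gen), the third summand is zero. Using $\kappa(1,1)=2w-2+|L|$, we find
$$e_{1,k}^*[\mu]_{w+k}\equiv\Big(w-1+\tfrac12\#\{l:c_l>0\}+\tfrac12\#\{\kappa\text{ factors}\}+\sum_{l\in[m],\,c_l=0}\nu_{1,l}\Big)[\mu]_w.\tag{5.1}$$

In (Deg), we have $\kappa(0,H_a)=w_a$. The second summand gives lower terms, and so does the third when $b>0$. For $b=0$, the third summand is $k$ times its value on the line $\tau_{a,1}$. Hence
$$e_{a,k}^*[\mu]_{w+k\epsilon_a}\equiv\Big(w_a+\sum_{l\in[m],\,c_l=0}\nu_{a,l}\Big)[\mu]_w+k\,[\mathsf B_a\mu]_w.\tag{5.2}$$
Here $\mathsf B_a$ is the derivation that kills the other generators and sends
$$\kappa(0,\gamma)\longmapsto\kappa\big(0,\ H_a\cdot p_*(\kappa(0,\gamma)|_{\tau_{a,1}})\big).$$

Modulo lower terms, $\delta_j^*$ fixes the $\kappa$ factors. It kills a monomial involving $\psi_j$ or $\psi_*$, and otherwise multiplies the evaluation classes at $j$ and $*$.

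Now treat monomials as formal symbols, defined for all $(w,I)$, and let the operators act by these leading terms. In each degree, the dual is a finite direct sum of standard modules with one variable of each color. To see this, fix the factors at the auxiliary markings and the number of $\kappa$ factors. Also fix the degree of the $\kappa$ part and the number of $j\in I$ with $c_j>0$. Take $W$ dual to the span of the $\kappa$ parts, and $\mathsf P$ dual to the span of the factors at $I$. Then (5.1) and (5.2) have the form in Definition 1.2.

The module $\mathsf P$ is finitely generated. Indeed, if a monomial has two undecorated markings, its dual basis vector is in the image of some $\delta_j$. In degree at most $i$, at most $i$ markings are decorated.

### 5.3. The action on graphs

*Proof of Proposition 5.1.* Define the *complexity* of a decorated class to be the lexicographically ordered tuple
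$$(\text{number of edges},\ \text{total genus of exceptional vertices},\ \text{number of }\kappa\text{ factors},\ \psi\text{-weight}).$$
In degree $i$ it takes finitely many values. By Lemma 5.2 it defines a finite increasing filtration of $H^i(\mathcal Y^m)$.

The map $\mathrm{gl}$ factors through a boundary divisor. We apply the formula for intersections of boundary strata [GrP, Appendix A]. It holds in (Deg) too, since the boundary has normal crossings. It expresses $\mathrm{gl}^*$ of a class with graph $\Gamma$ as a sum of two kinds of terms. In the first, the node of the tail is an edge of $\Gamma$, and there is an excess factor $-\psi-\psi'$. In the second, the node splits a vertex of $\Gamma$.

Restrict the part on the tail to $R_a$, apply $p_*$, multiply by $D_a$, and forget $*$. By §5.2 the result is a combination of decorated classes. The parts of an exceptional vertex remain exceptional, and a vertex that becomes unstable is contracted.

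The number of edges never increases. It is unchanged only when the tail is split off from one vertex $v$, carries no half-edge of $\Gamma$, and $v$ remains stable. The corresponding term is obtained by applying $e_{a,k}^*$ at $v$. Here the half-edges at $v$ count as auxiliary markings, with a twist depending only on the graph. If $v$ is exceptional, this term has smaller exceptional genus.

In the same way, modulo classes with fewer edges, $\delta_j^*$ acts at the vertex containing both $j$ and $*$, and is zero if there is no such vertex.

So the filtration is preserved. Sort the generators of a graded piece by their graph, forgetting the markings in $I$ and the weights of nonexceptional vertices. There are finitely many possibilities. For each, the operators act through a tensor product over the vertices, with unstable terms set to zero.

A nonexceptional vertex contributes the formal module of §5.2. An exceptional vertex contributes the dual of $I\mapsto H_*(\overline{\mathcal M}_{g_v,[m_v]\sqcup I})$, with $e_{1,k}=0$. In each degree this is a finitely generated $\mathbf{FS}^{\rm op}$ module by [T1]. Thus the dual of each graded piece is a submodule of a finite sum of standard modules. This proves the first assertion.

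For the second, let $\mathrm{ev}$ be the evaluation map to $X$ or $X\times X$. It is invariant, proper and $G$-equivariant. The decomposition theorem [BBD] and the connectedness of stabilizers give
$$R\,\mathrm{ev}_*\mathbb C\cong\bigoplus_{O,j}IC_{\overline O}[-j]\otimes V_{O,j},$$
where $O$ runs over the finitely many orbits.

The operators are morphisms between these complexes. So they act on the perverse cohomology sheaves, and hence on the multiplicity spaces $V_{O,j}$. The perverse Leray spectral sequence degenerates. Therefore $V_{O,j}=V_{O,j}\otimes IH^0(\overline O)$ is a subquotient of $H^{j-\dim O}(\mathcal Y^m)$, compatibly with the operators. Its dual is thus tame.

The perverse filtration expresses the cohomology of a fiber, in a given degree, through finitely many $V_{O,j}$ tensored with fixed stalks of the $IC_{\overline O}$. So the homology of the fiber is tame. ∎

## 6. The action on $\overline{\mathcal M}_{g,n}(X,\alpha)$

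*Proof of Theorem 1.3.* In (Gen) with $\alpha=0$, we have $Y_{w,I}=\overline{\mathcal M}_{w,I}\times X$. Proposition 5.1 and the Künneth formula prove this case.

In (Deg), it suffices to treat the system with three auxiliary markings. To see this, forget these markings over those $(w,I)$ for which the target space is nonempty. These indices define a submodule. The forgetful map is a composite of flat projective families of curves, so it is surjective on homology. It commutes with $\delta_j$ and $\mathrm{gl}$. It also respects the transfers, because $D_a$ is pulled back from $X$ and the map of universal curves has degree one on fibers.

We are now in the setting of §§3–4. By Proposition 4.1, it suffices to show that $H_i(Y^{\le s})$ is tame. By Proposition 3.2 and Lemma 2.3(1)–(2), it suffices to treat one system $S\to B$.

Use the localized operators of §3.2. The fibers of $U_r\to B$ are smooth and affine of dimension $r$. By Proposition 3.3(1) and (AV), we have $H^j_c(\widetilde S^{(r)})=0$ for $j<r$. So the open subsystem $\bigcup_{r>i}S^{(r)}$ has no Borel–Moore homology in degree $i$. Only the finitely many strata with $r\le i$ remain.

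For each such $r$, Propositions 3.3(2) and 5.1 show that the fibers of $\widetilde S^{(r)}\to U_r$ have tame homology in every degree. Proposition 3.3(1) and Lemma 2.3 then show that $H_i^{BM}(S^{(r)})$ is tame. Hence so is $H_i^{BM}(S)$. Finite generation follows from Theorem 2.1. ∎

*Proof of Theorem 1.1.* Let $M$ be the module in Theorem 1.3. Each $M_w$ is a finitely generated $\mathbf{FS}^{\rm op}$ module defined over $\mathbb Q$. By Theorem 2.1,
$$\prod_{a}\prod_{j\le h}(1-q_a^j)\cdot\sum_w[M_w]q^w$$
has finitely many nonzero coefficients. Each is an integer combination of classes $[M_w]$.

Taking Hilbert series in $t$ and applying [SS, Corollary 8.1.4] gives (1) and (2), after enlarging $h$. The series $\sum_n\dim\mathsf P_{[n]}^{S_n}t^n$ is rational for every finitely generated $\mathbf{FS}^{\rm op}$ module $\mathsf P$ [T3, Theorem 1.17]. This gives (3).

The operators of §2.3 are composites of pullbacks, traces and products with first Chern classes, with total Tate twist zero. So they are morphisms of rational mixed Hodge structures. By finite generation, every $M_{w,I}$ is a quotient of a direct sum of copies of finitely many fixed mixed Hodge structures. This gives (4). ∎
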